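# A Lefschetz theorem for the Gamma conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Gamma conjectures on the Stokes structure of the Dubrovin connection pass from a Fano manifold $Y$ to a smooth ample divisor $X$ with $-K_Y-X$ ample. This holds in topological $K$-theory and, in a form compatible with monodromy, for derived categories. No semisimplicity is assumed. We deduce the conjecture of Sanda and Shamoto for complete intersections of ample divisors in products of projective spaces, whenever adjunction gives an ample anticanonical class on the product. Bidegree $(1,1)$ recovers Gamma conjecture II for Milnor hypersurfaces.

## 1. Introduction

Dubrovin [Dub98] predicted that the irregular singularity of the quantum connection of a Fano manifold $X$ is governed by $D^b(X)$. For semisimple quantum cohomology, Gamma conjecture II of Galkin, Golyshev and Iritani [GGI16] makes this exact: the flat sections with pure exponential asymptotics should come from a full exceptional collection through the $\widehat\Gamma$-integral structure. It is known for Grassmannians [GGI16], toric Fano manifolds [FZ19], quadrics [HK23] and del Pezzo surfaces [HKLSu26]; see also [Li26]. Hu, Ke, Li and Song [HKLS26] proved it for the Milnor hypersurfaces $H_{n,m}\subset\mathbb P^n\times\mathbb P^m$, which have bidegree $(1,1)$.

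In higher degree, semisimplicity usually fails. The space of flat sections still has a *Stokes decomposition*, indexed by the distinct eigenvalues of $c_1(X)*_\tau$. Sanda and Shamoto [SS20] conjectured that it comes from a semiorthogonal decomposition of $D^b(X)$, and proved this for Fano complete intersections of index greater than one in a projective space. Galkin's topological version, Gamma conjecture III, asks only that it be defined over the integral $K$-group [Iri23, §2.4].

Our main application is proved in Section 6.

**Theorem 1.1.** *Let $X\subset\mathbb P^{n_1}\times\dots\times\mathbb P^{n_r}$ be a smooth complete intersection of dimension at least $3$, of multidegrees $(a_{j1},\dots,a_{jr})$ with all $a_{jk}\ge1$ and $\sum_j a_{jk}\le n_k$. For every $\tau\in H^2(X)$ and every admissible phase, the Stokes decomposition is induced by a semiorthogonal decomposition of $D^b(X)$. For general $\tau$, every component, with at most one exception, is generated by a single exceptional object.*

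For $H_{n,m}$ there is no exception, and we recover [HKLS26, Theorem 1.1]. Theorem 1.1 follows by induction from a general result. Property (M), defined in §2.3, is the Sanda–Shamoto conjecture together with the requirement that monodromy in the Kähler moduli act on the decompositions by tensoring with line bundles.

**Theorem 1.2.** *Let $Y$ be a Fano manifold, $L$ an ample line bundle with $-K_Y-L$ ample, and $X\in|L|$ smooth of dimension at least $3$.*

1. *If Gamma conjecture III holds for $Y$ on $H^2(Y)$, it holds for $X$ on $H^2(X)$.*
2. *If $Y$ has property (M), so does $X$.*

Both parts can be iterated, and the hypothesis of (1) holds whenever $Y$ satisfies Gamma conjecture II. Galkin and Iritani [GI19, Theorem 8.3] proved an analogue for Gamma conjecture I when $L$ is proportional to $-K_Y$. We need no proportionality.

The proof has two steps. First we write quantum Lefschetz as an integral transform, as in [Iri11, GI19, Cot22]. The eigenvalues $u(t)$ of $Y$ at $\tau+L\log t$ then give eigenvalues of $X$, namely the critical values of $u(t)-t$. Near one boundary divisor of the Kähler moduli, we show that the corresponding components are restricted from $Y$. This extends Kuznetsov's restriction of Lefschetz decompositions [Kuz06], whose link with the quantum spectrum was proposed by Kuznetsov and Smirnov [KS20].

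The next divisor of a complete intersection leads to a different boundary divisor, so we must also control the monodromy over the whole Kähler moduli. For this we let the roots of $u(t)=t+\lambda$ index decompositions of an auxiliary category, on which their braid monodromy acts by spherical twists. This is an algebraic version of the matching cycles of Donaldson and Seidel [Sei08].

We work with $\tau\in H^2$ throughout. In particular, we do not decide how a multiple eigenvalue splits in big quantum cohomology.

Section 2 states the conjectures, and Section 3 gives the integral transform. Sections 4 and 5 prove the two parts of Theorem 1.2. Section 6 proves Theorem 1.1. Two technical proofs are left to the appendices.

## 2. Preliminaries

### 2.1. Stokes decompositions

Let $X$ be Fano. We write $H^*(X)$ for its even cohomology, $K(X)$ for its topological $K$-group modulo torsion, and $q^d=e^{\tau\cdot d}$. Flat sections of the Dubrovin connection satisfy
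$$\partial_\xi s=-z^{-1}\xi*_\tau s,\qquad z^2\partial_zs=(c_1(X)*_\tau-z\mu)s,$$
where $\mu$ is the grading operator. Let $S_X$ be Givental's fundamental solution. For $E\in K(X)_{\mathbb C}$, Iritani [Iri09] defines the flat section
$$\mathcal Z_X(E)=(2\pi)^{-\dim X/2}S_X(\tau,z)z^{-\mu}z^{c_1(X)}\widehat\Gamma_X\sum_k(2\pi\mathbf i)^k\mathrm{ch}_k(E).$$
For a line bundle $M$, identified with its first Chern class, we have
$$\mathcal Z(E\otimes M)(\tau+2\pi\mathbf iM,z)=\mathcal Z(E)(\tau,z),\qquad \big(\mathcal Z(E)(\tau,e^{-\pi\mathbf i}z),\mathcal Z(F)(\tau,z)\big)=\chi(E,F).\tag{2.1}$$
The Euler form $\chi$ is unimodular on $K(X)$. Define the decay rate
$$\delta_{\tau,\theta}(E)=\liminf_{r\to0}\,-r\log\|\mathcal Z(E)(\tau,re^{\mathbf i\theta})\|.$$

A phase $\phi\in\mathbb R$ is *admissible* if $e^{\mathbf i\phi}$ is parallel to no nonzero difference of eigenvalues. Consider any system $z^2s'=(A+O(z))s$ with holomorphic coefficients. By the splitting lemma [Bal00, Chapter 8], it can be block-diagonalized along the generalized eigenspaces of $A$ on a sector of opening greater than $\pi$ bisected by $\phi$. The gauge transformation and its inverse are bounded near $0$. A nonzero solution in the block of $u$ has $\log\|s\|=-\mathrm{Re}(u/z)+o(1/|z|)$.

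This gives the *Stokes decomposition* $K(X)_{\mathbb C}=\bigoplus_uK_u(\tau,\phi)$. The dimension of $K_u$ is the multiplicity of $u$, and
$$\delta_{\tau,\theta}\Big(\sum_uE_u\Big)=\min_{E_u\neq0}\mathrm{Re}(e^{-\mathbf i\theta}u)\qquad(E_u\in K_u,\ |\theta-\phi|\le\pi/2).\tag{2.2}$$
We order the eigenvalues by decreasing $\mathrm{Im}(e^{-\mathbf i\phi}u)$. By (2.1) and (2.2), $\chi(K_u,K_{u'})=0$ if $u$ comes after $u'$.

### 2.2. Markings

Fix a finite set of marked points in $\mathbb C$. An *arc* is an embedded path from a marked point to infinity that avoids the other marked points and is eventually straight. It carries a real argument of its final direction, its *end-phase*. A *system* consists of disjoint arcs, one from each point, whose end-phases differ by less than $2\pi$. We order them by decreasing end-phase, with parallel ends ordered as in §2.1.

Let $\mathcal T$ be a triangulated category with a Serre functor, or a vector space with a nondegenerate bilinear form. A *marking* of $\mathcal T$ assigns to each isotopy class of systems a semiorthogonal decomposition into admissible, possibly zero, components, subject to one rule. If $\gamma_1,\gamma_2$ are consecutive and $\gamma_2$ is rerouted around the initial point of $\gamma_1$ so as to precede it, then its component undergoes left mutation through that of $\gamma_1$.

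We use the following standard consequences of the braid relations for mutations [BK89].

- A decomposition attached to one system extends to a unique marking.
- The component $\mathcal T_\gamma$ depends only on the isotopy class of $\gamma$.
- Adding $2\pi$ to the end-phase applies the Serre functor.
- If $\gamma,\gamma'$ are disjoint and their end-phases satisfy $0<\phi'-\phi<2\pi$, then $\mathrm{Hom}(\mathcal T_\gamma,\mathcal T_{\gamma'})=0$.

When the points move without colliding, markings are transported by isotopy. A family of markings is *locally constant* if it is compatible with this transport.

**Lemma 2.1.** *Mark the eigenvalues of $c_1(X)*_\tau$, and possibly further points $u$ with $K_u=0$.*

1. *For $E\ne0$, $\delta_{\tau,\theta}(E)$ is continuous, and the decay estimate it expresses is locally uniform.*
2. *Attach $K_u(\tau,\phi)$ to the ray from $u$ of phase $\phi$. These decompositions belong to a single marking, the* Stokes marking, *which is locally constant while the points stay distinct.*
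3. *If $\gamma\subset\{\mathrm{Re}(e^{-\mathbf i\theta}w)\ge b\}$ has end-phase in $(\theta-\frac\pi2,\theta+\frac\pi2)$, then $\delta_{\tau,\theta}\ge b$ on $K_\gamma$.*
4. *For admissible $(\tau',\phi')$ near an admissible $(\tau,\phi)$, the space $K_u(\tau,\phi)$ is the sum of the $K_{u'}(\tau',\phi')$ with $u'$ near $u$.*

*Proof.* By Gronwall's inequality, the functions $r\log\|\mathcal Z(E)(\tau,re^{\mathbf i\theta})\|$ are locally Lipschitz in $(\tau,\theta)$, uniformly for $r\le1$. This proves (1). Part (4) follows from (1) and (2.2) with $\theta=\phi\pm\pi/2$.

For (2), fix any $(\tau_0,\phi_0)$, and let $R_u$ be the set of marked points on the ray from $u$ of phase $\phi_0$. A thin sector around this ray is the intersection of two half-planes to which (2.2) applies. By (1), the sum $\bigoplus_{v\in R_u}K_v(\tau,\phi)$ is therefore the same for all admissible $(\tau,\phi)$ nearby. The mutations relating two such systems of rays also preserve these sums, since a component is only mutated through components farther along its ray. Semiorthogonality recovers $K_u$ from this sum and its other summands. Induction on $|R_u|$ proves (2).

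For (3), take the system of rays with phase slightly greater than $\theta-\pi/2$. The rays starting in the half-plane come first, and $\gamma$ is obtained by braiding these alone. Now apply (2.2). ∎

### 2.3. The conjectures

The projection onto an admissible subcategory $\mathcal D\subset D^b(X)$ is a Fourier–Mukai functor. It induces an idempotent on $K(X)$, whose image we denote by $K(\mathcal D)$.

*Gamma conjecture III* on $H^2(X)$ says that $K(X)=\bigoplus_uK(X)\cap K_u(\tau,\phi)$ for all $\tau\in H^2(X)$ and admissible $\phi$. The *Sanda–Shamoto conjecture* asks for a semiorthogonal decomposition $\langle\mathcal D_u\rangle$ with $K(\mathcal D_u)_{\mathbb C}=K_u(\tau,\phi)$. The original formulations assume that the connection is of exponential type, which we do not need.

**Definition 2.2.** Let $c_0(\tau)$ be a linear combination of the $q^d$ with $d$ effective and $c_1(X)\cdot d=1$. Mark $c_0(\tau)$ and the eigenvalues, and let $U_X\subset H^2(X)$ be the set where the number of marked points is maximal. We say that $X$ has *property (M)* if, for some $c_0$, there is a locally constant family of markings $\mathcal D(\tau)$ of $D^b(X)$ over $U_X$ which induces the Stokes markings and satisfies
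$$\mathcal D_\gamma(\tau+2\pi\mathbf iM)=\mathcal D_\gamma(\tau)\otimes M\qquad(M\in\mathrm{Pic}\,X).$$

The set $U_X$ is connected and dense. By Lemma 2.1(2) and (4), either conjecture holds on all of $H^2(X)$ once it holds for one system at one point of $U_X$: we mutate, and then merge consecutive components. If $c_0$ is not an eigenvalue, its component is merged with a neighbour. Thus (M) implies both conjectures.

Lemma 2.1(4) also holds on the convergence domain of big quantum cohomology. Hence Gamma conjecture II implies Gamma conjecture III on $H^2(X)$.

## 3. Quantum Lefschetz as a Hankel transform

In Sections 3–5, $\iota:X\to Y$ and $L$ are as in Theorem 1.2. We identify $H^2(X)$ with $H^2(Y)$. Let $A(t)$ and $B(t)$ be the quantum multiplications by $c_1(Y)$ and $L$ at $\tau+L\log t$. They are commuting matrix polynomials in $t$, nilpotent at $t=0$.

Choose $\kappa<1$ with $L\cdot d\le\kappa\,c_1(Y)\cdot d$ for all effective $d$. After conjugation by $|t|^{\kappa\mu}$, both matrices are $O(|t|^\kappa)$ for $|t|\ge1$. Hence, for $|t|\ge1\ge|z|$ and bounded arguments,
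$$\mathrm{Spec}\,A(t),\ \mathrm{Spec}\,B(t)=O(|t|^\kappa),\qquad \|\mathcal Z_Y(E)(\tau+L\log t,z)\|\le e^{C|t|^\kappa/|z|}.\tag{3.1}$$
Writing $\ell=L\cdot d$, put
$$c=\sum_{c_1(X)\cdot d=1}N_dq^d,\qquad N_d=\ell!\,\langle\psi^{\ell-1}[\mathrm{pt}]\rangle^Y_{0,1,d}.$$

**Proposition 3.1.** *Let $C$ be a Hankel contour on which $\arg t$ runs from $\arg z-\pi$ to $\arg z+\pi$. There is $G(z)\in GL(H^*(Y)[z])$ such that, for all $E\in K(Y)_{\mathbb C}$,*
$$\frac1{2\pi\mathbf i}\int_Ce^{t/z}\mathcal Z_Y(E)(\tau+L\log t,z)\,dt=\Big(\frac z{2\pi}\Big)^{1/2}e^{-c/z}\,G(z)\,\iota_*\mathcal Z_X(\iota^*E)(\tau,z).$$

*Proof.* Write $S_Y^{-1}\alpha=e^{\tau/z}\sum_dq^dJ_{\alpha,d}(z)$, and set
$$I_\alpha=e^{\tau/z}\sum_dq^dJ_{\alpha,d}(z)\prod_{k=1}^{L\cdot d}(L+kz).$$
Counting degrees gives $I_1=1+(\tau+c)/z+O(z^{-2})$.

The quantum Lefschetz theorem [CG07, Theorem 2] places the same modification of the big $J$-function on the Euler-twisted Givental cone. Its derivative $I_\alpha$ is therefore tangent to that cone. The twisted fundamental solution restricts to $S_X$ ([KKP03], [Iri11, Proposition 2.4]). Hence
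$$\iota^*I_\alpha=e^{c/z}S_X(\tau,z)^{-1}\iota^*V(z)\alpha,\tag{3.2}$$
where $V=\mathrm{id}+\sum_{d\ne0}q^dV_d(z)$, and $V_d$ is polynomial in $z$ and homogeneous of degree $-c_1(X)\cdot d<0$. So $V-\mathrm{id}$ lowers cohomological degree, and $V$ is invertible over $\mathbb C[z]$.

By (3.1), we may integrate the $q$-expansion of $\mathcal Z_Y(E)$ term by term. Hankel's formula gives
$$\frac1{2\pi\mathbf i}\int_Ce^{t/z}t^{\ell-L/z}dt=\frac{L\,z^{-L/z}}{\Gamma(1+L/z)}\prod_{k=1}^\ell(L-kz).$$
Pair the integral with $\alpha$, using that $S(-z)^{-1}$ is the adjoint of $S(z)$. The product over $k$ produces $I_\alpha(-z)$, and the factor $L$ turns $\int_Y$ into $\int_X$. For the remaining factors, use
$$f(L/z)z^{-\mu}=z^{-\mu}f(L),\qquad \iota^*z^{-\mu}=z^{1/2}z^{-\mu}\iota^*,\qquad\widehat\Gamma_X=\iota^*\big(\widehat\Gamma_Y/\Gamma(1+L)\big).$$
The formula now follows from (3.2), with $G(z)$ the adjoint of $V(-z)$. ∎

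The Lefschetz theorems give an orthogonal sum $H^*(X)=\mathrm{im}\,\iota^*\oplus\ker\iota_*$, with $\ker\iota_*$ in the middle degree. By (3.2), the connection preserves both summands. The next result is proved in Appendix A. For complete intersections in a projective space, compare [Ke24].

**Proposition 3.2.** *The operator $c_1(X)*_\tau$ acts on $\ker\iota_*$ as $-c$.*

From now on we add $c$ to the eigenvalues of $X$ and multiply its flat sections by $e^{-c/z}$. This does not change Stokes decompositions. We mark the point $0$, which amounts to taking $c_0=-c$. For $Y$ we necessarily have $c_0=0$, since $c_1(Y)$ is a sum of two ample classes.

**Lemma 3.3.** *Every nonzero eigenvalue of $X$ is an eigenvalue, of at least the same multiplicity, of $A-t$ on $\mathcal M=H^*(Y)[t^{\pm1}]/(t-B)$.*

*Where the distinct eigenvalues $u(t)$ of $A$ have constant multiplicities $m_u$, the support of $\mathcal M$ consists of the critical points of the functions $u(t)-t$. A nondegenerate critical point contributes its critical value with multiplicity $m_u$.*

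*Proof.* For $\alpha\in H^*(Y)[t,z]$, put $I(\alpha)=\int_Ce^{t/z}(\alpha,\mathcal Z_Y(E))\,dt$. Integration by parts shows that $I$ vanishes on the image of $\Theta=t-B+z\partial_t\circ t$. For constant $\alpha$,
$$z^2\partial_zI(\alpha)=I\big((A-t+z\mu)\alpha\big).$$
Give $t^k\alpha$ the weight $k+\kappa\deg_{\mathbb C}\alpha$. Then $t$ is the leading term of $\Theta$, so $H^*(Y)[t,z]=H^*(Y)[z]\oplus\mathrm{im}\,\Theta$.

The integrals in Proposition 3.1 therefore solve a system $z^2s'=(U+O(z))s$, with $U$ dual to the action of $A-t$ on $H^*(Y)[t]/(t-B)$. That proposition embeds the flat sections with values in $\mathrm{im}\,\iota^*$ among these solutions and preserves decay rates. Compare multiplicities using (2.2) for general $\theta$. The part of the module at $t=0$ and the summand $\ker\iota_*$ contribute only the eigenvalue $0$. This proves the first claim.

Flatness gives $t\partial_tA=B+[B,\mu]$. Taking the trace against a joint spectral projector of $A$ and $B$ shows that $B$ has the single eigenvalue $tu'(t)$ on the generalized eigenspace of $u$. On that space $\det(t-B)=t^{m_u}(1-u')^{m_u}$, which proves the rest. ∎

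## 4. Stokes decompositions near the boundary

### 4.1. Branches and saddles

Fix a general $\tau$ and work at $\tau_0=\tau+L\log y$ with $y>0$. All limits refer to $y\to0$.

The marked points of $Y$ at $\tau_0+L\log t$ are algebraic functions of $x=yt$ that vanish at $x=0$. By (3.1), they are $o(|t|)$ uniformly for $|t|\ge1/2$. For $0<|t|\le3$ they are distinct holomorphic functions of $\log t$, which we call *branches*. Each nonzero branch, and each difference of two distinct branches, has the form
$$ax^s(1+O(|x|^\eta)),\qquad s,\eta>0.$$
We call $s$ its *exponent* and $\arg a+s\phi$ its *direction at $\phi$*.

A *saddle* is a pair $p=(u,\phi)$, where $\phi\in\mathbb R$ and $u$ is a branch of exponent $s<1$ whose direction at $\phi$ is $\phi$ modulo $2\pi$. The phases of saddles form a discrete $2\pi$-periodic set. We may assume:

**(G)** For each saddle $(u,\phi)$ of exponent $s$, no difference of branches of exponent $s'\neq s$ has direction $\phi$ modulo $\pi$ at $\phi$.

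Indeed, replacing $\tau$ by $\tau+\mathbf i\psi L$ changes the angle in question by $\psi(s'-s)/(1-s)$.

By (G), two saddles $(u,\phi)$ and $(\tilde u,\phi)$ have the same exponent, and $\tilde u/u$ tends to some $\alpha>0$. If $\alpha=1$ and $\tilde u\ne u$, the direction of $\tilde u-u$ is not parallel to $\phi$.

**Lemma 4.1.** *Each saddle $p=(u,\phi)$ gives a nondegenerate critical point $t_p$ of $u(t)-t$, with*
$$t_p\to0,\qquad \arg t_p\to\phi,\qquad v_p:=u(t_p)-t_p\sim(1/s-1)t_p.$$
*The saddles in one period account for the whole support of $\mathcal M$, and their values $v_p$ are distinct. For saddles of the same phase, $\arg(v_{\tilde p}-v_p)$ tends to the direction of $\tilde u-u$.*

*Proof.* A point $t$ of the support is an eigenvalue of $B$. So $|t|\le C(1+|yt|)^\kappa$, and $t$ is bounded. Then $yt\to0$, and hence $t\to0$. The equation $u'(t)=1$ has no solution there for the zero branch or for $s\ge1$. For $s<1$ it reads $t^{1-s}=say^s(1+o(1))$, and the implicit function theorem gives the points $t_p$.

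If $\alpha\ne1$, then $v_{\tilde p}/v_p\to\alpha^{1/(1-s)}$. If $\alpha=1$, differentiate the critical value of $u+\nu(\tilde u-u)-t$ with respect to $\nu\in[0,1]$. This gives $v_{\tilde p}-v_p\sim(\tilde u-u)(t_p)$. ∎

Fix a small $\epsilon>0$. Let $K_p\subset K(Y)_{\mathbb C}$ be the component of the ray from $u(t)$ of phase $\phi+\epsilon$, where $\arg t=\phi+o(1)$ and $0<|t|\le3$. This phase stays admissible, so $K_p$ depends neither on $t$ nor on the small number $\epsilon$. If $Y$ has property (M), let $\mathcal B_p\subset D^b(Y)$ be the corresponding subcategory.

Let $\gamma_p$ be the ray from $v_p$ of phase $\phi+\epsilon$. Choose $\phi_0$ that is not the phase of a saddle. The ray from $0$ of phase $\phi_0$ and the $\gamma_p$ with $\phi\in(\phi_0-2\pi,\phi_0)$ form the *radial system*. By Lemma 4.1, saddles of the same phase are ordered in the same way for $X$ and for $Y$.

### 4.2. Semiorthogonality

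Let $s_0$ be the smallest exponent of a nonzero branch. The following lemma is proved in Appendix B.

**Lemma 4.2.** *Fix $R>1$. Let $u$ be a branch of exponent $s$ with $\arg u(t_0)=\phi+o(1)$. Let $t$ move from $t_0$ within $0<|t|\le1$, with $\arg t$ monotone and $\int|yt|^\eta|d\log t|=o(1)$. The ray from $u(t_0)$ of phase $\phi+\epsilon$ is transported to an arc whose points $w$ satisfy*
$$\arg w\in\phi+[s_0,s]\cdot\arg(t/t_0)+O(\epsilon),$$
*and whose end-phase satisfies the same bound. Moreover, each point satisfies either $|w|\ge R|u(t)|$, or both $|w/u(t)|\ge1-\epsilon$ and $\arg(w/u(t))=O(\epsilon)$.*

**Lemma 4.3.** *The map $\iota^*$ is isometric on each $K_p$, and the $\iota^*K_p$ are semiorthogonal in the order of the radial system. If $Y$ has property (M), then $\iota^*$ is fully faithful on each $\mathcal B_p$, and the $\iota^*\mathcal B_p$ are semiorthogonal in the same order.*

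*Proof.* We treat categories; the same proof applies to $\chi$ by (2.1). Saddles of the same phase give components of one decomposition of $D^b(Y)$. In view of the sequence $0\to L^{-1}\to\mathcal O_Y\to\mathcal O_X\to0$, it suffices to prove
$$\mathrm{Hom}(\mathcal B_p\otimes L^k,\mathcal B_{p'})=0\quad\text{for }k\in\{0,1\},\ \ 0\le\phi'-\phi<2\pi,\ \ (k,\phi'-\phi)\ne(0,0).\tag{4.1}$$

The category $\mathcal B_p\otimes L^k$ belongs to the ray of phase $\phi+\epsilon$ at $\log t=\mathbf i(\phi+2\pi k)$. Move along the unit circle to $\log t=\mathbf i\phi'$. By Lemma 4.2, the points of the transported arc satisfy
$$\phi'-\arg w=(1-s')(\phi'-\phi)+2\pi ks'+O(\epsilon)$$
for some $s'\in[s_0,s]\subset(0,1)$. These numbers stay in a compact subset of $(0,2\pi)$ independent of the small $\epsilon$. So the arc is disjoint from the ray defining $\mathcal B_{p'}$, and its end-phase is smaller by less than $2\pi$. This proves (4.1). ∎

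### 4.3. Identification of the components

**Proposition 4.4.** *For small $y$, the nonzero eigenvalues of $X$ at $\tau_0$ are the $v_p$, and $K_{\gamma_p}=\iota^*K_p$.*

*Proof.* Let $p=(u,\phi)$ and $0\ne E\in K_p$. Fix $\theta$ with $|\theta-\phi|<\pi/2$, perpendicular to no direction at $\phi$ of a difference of branches. We first show that
$$\delta_{\tau_0,\theta}(\iota^*E)\ge\mathrm{Re}(e^{-\mathbf i\theta}v_p).\tag{4.2}$$

Deform $C$ to the segment $t=t_p+\mathbf i\rho|t_p|e^{\mathbf i\theta}$, $|\rho|\le\rho_1$, continued by two rays of directions $\theta\pm(\pi/2+\beta)$. Here $\beta>0$ is small and $\rho_1$ is large. Write $\delta(t)$ for the decay rate of $E$ at $(\tau_0+L\log t,\theta)$. It suffices to prove
$$\delta(t)\ge\mathrm{Re}\big(e^{-\mathbf i\theta}(t+v_p)\big)\qquad(t\in C).\tag{4.3}$$
Indeed, Proposition 3.1 then gives (4.2), using Lemma 2.1(1) on a compact part of $C$ and (3.1) on the tails.

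For $|t|\ge1$, the right side of (4.3) is at most $-\frac12|t|\sin\beta$. All eigenvalues are $o(|t|)$ there, so (4.3) holds. For $|t|\le1$ we prove
$$\delta(t)\ge b:=\mathrm{Re}(e^{-\mathbf i\theta}u(t_p)).$$
This is enough, since $\mathrm{Re}(e^{-\mathbf i\theta}t)\le\mathrm{Re}(e^{-\mathbf i\theta}t_p)$ on $C$.

On the segment, $\mathrm{Re}(e^{-\mathbf i\theta}u(t))/|u(t_p)|$ has a critical point at $\rho=0$. It converges in $C^2$ to
$$f(\rho)=\mathrm{Re}(e^{\mathbf i(\phi-\theta)}T^s),\qquad T=1+\mathbf i\rho e^{\mathbf i(\theta-\phi)}.$$
The derivative $f'(\rho)=s|T|^{s-1}\sin((1-s)\arg T)$ has the sign of $\rho$, and $f''(0)>0$. For $|\rho|\le\rho_0$ with $\rho_0$ small, the real parts of the rotated branches remain distinct. By continuity, $\delta(t)=\mathrm{Re}(e^{-\mathbf i\theta}u(t))\ge b$ there.

On the rest of $C\cap\{|t|\le1\}$, apply Lemma 4.2 with $t_0=t_p$. Since $s<1$ and $\beta$ is small, $\arg w$ stays in a compact subinterval of $(\theta-\frac\pi2,\theta+\frac\pi2)$ on the transported arc. So $\mathrm{Re}(e^{-\mathbf i\theta}w)\ge b$ whenever $|w/u(t_p)|$ is large. This covers the two rays if $\rho_1$ is large, and the first alternative of the lemma if $R$ is large. In the remaining case $\rho_0\le|\rho|\le\rho_1$, and for small $\epsilon$ the monotonicity of $f$ gives
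$$\mathrm{Re}(e^{-\mathbf i\theta}w)\ge(1-O(\epsilon))\,\mathrm{Re}(e^{-\mathbf i\theta}u(t))>b.$$
Lemma 2.1(3) gives $\delta(t)\ge b$. This proves (4.2).

By Lemmas 3.3 and 4.1, the nonzero eigenvalues of $X$ are among the $v_p$, and $\dim K_{\gamma_p}\le m_u=\dim\iota^*K_p$. Apply (4.2) for two phases close to $\phi\pm\pi/2$. The two half-planes meet in a thin sector with vertex $v_p$. Its other marked points are the $v_{\tilde p}$ with $\tilde p=(\tilde u,\phi)$ and $\lim\tilde u/u>1$. By (2.2),
$$\iota^*K_p\subset K_{\gamma_p}\oplus W,\qquad W=\bigoplus_{\tilde p}K_{\gamma_{\tilde p}}.$$
By induction on the number of such $\tilde p$, we have $W=\bigoplus\iota^*K_{\tilde p}$. These saddles come after $p$, so $\chi(W,\cdot)$ vanishes on both $K_{\gamma_p}$ and $\iota^*K_p$. As $\chi$ is nondegenerate on $W$, we get $\iota^*K_p\subset K_{\gamma_p}$. The dimension bound gives equality. ∎

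*Proof of Theorem 1.2(1).* Each $K_p$ is spanned by a sublattice of $K(Y)$ on which $\chi$ is unimodular. By Lemma 4.3, the restrictions of those in the radial system span a unimodular sublattice $\Lambda\subset K(X)$. So $K(X)=\Lambda^\perp\oplus\Lambda$. By Proposition 4.4, the decomposition attached to the radial system is integral, which suffices by §2.3. ∎

## 5. Monodromy

Assume that $Y$ has property (M). The $\iota^*\mathcal B_p$ are saturated, hence admissible [BK89]. Let $\mathcal R$ be the right orthogonal of those in the radial system. Attaching
$$D^b(X)=\langle\mathcal R,(\iota^*\mathcal B_p)_p\rangle\tag{5.1}$$
to that system defines a marking $\mathcal D$ at $\tau_0$. By Proposition 4.4, it induces the Stokes marking. Increasing the phase of a saddle by $2\pi$ tensors $\mathcal B_p$ with $\omega_Y\otimes L$, so $\mathcal D_{\gamma_p}=\iota^*\mathcal B_p$ for every saddle. It remains to compute the monodromy of $\mathcal D$.

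### 5.1. An auxiliary category

Let $\pi:P\to Y$ be the projective completion of the line bundle $\omega_Y\otimes L$, with zero section $Y_0$ and infinity section $Y_\infty$. The divisor
$$\widetilde Y=Y_\infty\cup\pi^{-1}(X)$$
is projective and Gorenstein. Let $j:X\to\widetilde Y$ be the inclusion of the Cartier divisor $X_0=Y_0\cap\widetilde Y$, whose normal bundle is $\omega_X$. Since $\widetilde Y$ has relative degree one, we have
$$R\pi_*\mathcal O_{\widetilde Y}=\mathcal O_Y,\qquad\omega_{\widetilde Y}=\pi^*(\omega_Y\otimes L)(-X_0),\qquad j^*\omega_{\widetilde Y}=\mathcal O_X.\tag{5.2}$$
So $\mathcal N=\mathrm{Perf}(\widetilde Y)$ has a Serre functor and a decomposition $\langle\mathcal C,\pi^*D^b(Y)\rangle$, where $\mathcal C=\ker\pi_*$.

The functor $j_*$ is spherical, and its cotwist is a shift of the Serre functor. The restriction of such a functor to an admissible subcategory $\mathcal A$ is again spherical [Add16, §2]. Writing $\mathrm{pr}_{\mathcal A}$ for the right adjoint of the inclusion, we obtain an autoequivalence of $\mathcal N$:
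$$T_{\mathcal A}=\mathrm{Cone}(j_*\mathrm{pr}_{\mathcal A}j^!\to\mathrm{id}).$$

Suppose $\mathcal N$ has a marking. A braid $h$ transports it to the marking $(h_*\mathcal N)_{h(a)}=\mathcal N_a$. Let $h$ be the counterclockwise half twist of two consecutive arcs $a_+,a_-$ of a system, so that $h(a_-)=a_+$. We say that an admissible $\mathcal A\subset D^b(X)$ *realizes* $h$ if
$$j_*\mathcal A\subset\mathcal P:=\langle\mathcal N_{a_+},\mathcal N_{a_-}\rangle\qquad\text{and}\qquad T_{\mathcal A}\mathcal N_{a_+}=\mathcal N_{a_-}.$$

**Lemma 5.1.**

1. *If $\mathcal A$ realizes $h$, then $T_{\mathcal A}$ takes the marking to its transport by $h$. Realizing $h$ does not depend on the chosen system.*
2. *For $F\in{}^\perp\mathcal A$, we have functorially $T_{\mathcal A}j_*F\cong j_*\mathbb L_{\mathcal A}F$, where $\mathbb L$ denotes left mutation.*
3. *If $\mathcal N_{a_+}=\pi^*\mathcal B_p(-X_0)$ and $\mathcal N_{a_-}=\pi^*\mathcal B_p$, then $\iota^*\mathcal B_p$ is the unique admissible subcategory realizing $h$.*

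*Proof.* (1) By (5.2), the Serre functor acts on $j_*F$ as a shift. So $j_*\mathcal A$ is orthogonal on both sides to the other components of the system. Hence $T_{\mathcal A}$ fixes those components and preserves $\mathcal P$. It takes the given decomposition of $\mathcal P$ to the one beginning with $\mathcal N_{a_-}$, as does $h_*$.

Any other system adapted to $h$ is obtained by a power of $h$ and by braids that treat $a_+,a_-$ as one strand. By two-sided orthogonality, the corresponding mutations preserve the first condition. The second follows from $T_{\mathcal A}\mathcal N=h_*\mathcal N$.

(2) There is a triangle $F\to j^!j_*F\to F\otimes\omega_X[-1]$. By Serre duality, $\mathrm{pr}_{\mathcal A}$ kills its last term.

(3) For $E\in\mathcal B_p$, we have $j^!(\pi^*E(-X_0))=\iota^*E[-1]$ and a triangle
$$j_*\iota^*E[-1]\to\pi^*E(-X_0)\to\pi^*E.$$
So $\iota^*\mathcal B_p$ realizes $h$.

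Suppose that $\mathcal A$ also does. Let $F'$ be the projection of an object of $\mathcal A$ to $(\iota^*\mathcal B_p)^\perp$. Then
$$j_*F'\in\mathcal P\cap(\pi^*\mathcal B_p)^\perp=\pi^*\mathcal B_p(-X_0),$$
so its support is a union of fibres of $\pi$. No fibre lies in $X_0$, so $F'=0$. Thus $\mathcal A=\iota^*\mathcal B'$ for some $\mathcal B'\subset\mathcal B_p$. Finally,
$$\pi^*\mathcal B_p=T_{\mathcal A}\big(\pi^*\mathcal B_p(-X_0)\big)\subset\langle\pi^*\mathcal B_p(-X_0),\pi^*\mathcal B'\rangle,$$
which forces $\mathcal B'=\mathcal B_p$. ∎

### 5.2. The roots of $u(t)=t+\lambda$

Let $P_\tau(w)$ be the monic polynomial, with coefficients Laurent polynomials in $q$, whose simple roots for $\tau\in U_Y$ are the marked points of $Y$. Let $N$ be its degree, and put
$$Q_{\tau,\lambda}(t)=P_{\tau+L\log t}(t+\lambda).$$
By (3.1), this is a monic polynomial of degree $N$ in $t$. Its constant term is $\lambda^N$. In the $t$-plane we mark $0$ and the roots of $Q$. Call $\lambda$ *singular* if two of these points coincide.

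Consider the following condition on $(\tau,\log\lambda)$.

**(∗)** For some $r<|\lambda|$, every $t$ with $|t+\lambda|\le r$ has $\tau+L\log t\in U_Y$, and all marked points $u(t)$ of $Y$ have modulus less than $r$ there.

Under (∗), Rouché's theorem gives a unique solution of $w=u(-\lambda+\nu w)$ for each $u$ and each $\nu\in[0,1]$. Different $u$ give different solutions. Up to translation, this is an isotopy from the marked points of $Y$ at $\log t=\log\lambda-\pi\mathbf i$ to the roots of $Q$.

We use it to mark $\mathcal N$. The ray from $0$ of phase $\arg\lambda$ carries $\mathcal C$. An arc that avoids this ray and has end-phase in $(\arg\lambda-2\pi,\arg\lambda)$ carries $\pi^*$ of the corresponding component of $D^b(Y)$. By property (M) for $Y$, these markings are locally constant where (∗) holds, and adding $2\pi\mathbf iM$ to $\tau$ tensors them with $\pi^*M$.

In the next three lemmas the parameter is $\tau_0$, and paths are taken in the $\log\lambda$-plane.

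**Lemma 5.2.** *These markings extend to a locally constant family over the nonsingular $\lambda$ with $|\lambda|\ge1$. The singular values with $0<|\lambda|\le1$ are the $v_p$.*

*Proof.* Let $x_1,\dots,x_k\in\mathbb C^\times$ be the points at which $\tau+L\log x\notin U_Y$. Fix small disjoint discs $D_i$ around them. For small $y$, condition (∗) holds if $|\lambda|\ge1$ and $-y\lambda$ lies outside the interiors of the $D_i$. A multiple root $t$ of $Q$ is either a critical point of some $u(t)-t$, or satisfies $yt=x_i$. With Lemma 4.1, this proves the second claim.

For $-y\lambda\in D_i$, the numbers $t+\lambda$ stay in small disjoint discs around the distinct marked points $w$ of $Y$ at $x_i$. Those near $w$ can collide only at $\lambda=w-x_i/y$. Write the braid along $\partial D_i$ as $\prod_wb_w$, with $b_w$ supported near $w$. Every loop over $D_i$ then gives a product of powers of the $b_w$.

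The product $\prod_wb_w$ fixes the marking, because (∗) holds on $\partial D_i$. In a suitable system the $b_w$ act on disjoint groups of consecutive components. So each of them fixes the marking. ∎

Let $\gamma$ be an arc from a nonzero eigenvalue of $X$ that avoids the other singular values. Its end-phase lifts it to the $\log\lambda$-plane. Consider the loop that comes in along $\gamma$, circles its initial point counterclockwise, and returns. Its braid is a half twist $h_\gamma$ of the points marked for large $\lambda$.

**Lemma 5.3.** *For each saddle $p$, the braid $h_{\gamma_p}$ is the half twist of consecutive arcs $a_+,a_-$ with $\mathcal N_{a_+}=\pi^*\mathcal B_p(-X_0)$ and $\mathcal N_{a_-}=\pi^*\mathcal B_p$.*

*Proof.* Let $p=(u,\phi)$ and $T=t/t_p$.

*Step 1: a slit that no root crosses.* Suppose that $\tilde u(t)=t+\lambda$, where $\lambda\in\gamma_p$, $|\lambda|\le1$ and $\arg t$ is near $\phi$. Then $|\tilde u(t)|\ge\max(|t|,|\lambda|)$, and $\arg\tilde u(t)$ is near $\phi$. So $(\tilde u,\phi)$ is a saddle, $\tilde u/u\to\alpha>0$, and $T$ stays in a compact subset of $\mathbb C^\times$. In the limit,
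$$\alpha T^s/s-T\in(1/s-1)+\mathbb R_{\ge0}e^{\mathbf i\epsilon}.\tag{5.3}$$

For $T>0$, the left side is real and concave, with maximum $\alpha^{1/(1-s)}(1/s-1)$. So (5.3) has no positive solution if $\alpha<1$, and only $T=1$ if $\alpha=1$. If $\alpha>1$, it has two, $T_\alpha^-<1<T_\alpha^+$, at which the derivative is positive and negative respectively.

Let the slit $\sigma$ be the ray $T>0$, indented by small semicircles below each $T_\alpha^-$ and above each $T_\alpha^+$. On $\sigma$, only the solution $\alpha=1$, $T=1$ remains. Near it, write
$$\lambda-v_p=(\tilde u-u)(t)+\big(u(t)-t-v_p\big).$$
On $\sigma$, the second term is zero or has argument $\phi+\pi+o(1)$. By (G), the first is zero or has direction not parallel to $\phi$. For small $\epsilon$, the sum lies in $\mathbb R_{\ge0}e^{\mathbf i(\phi+\epsilon)}$ only if both terms vanish.

Thus no root meets $\sigma$ until $\lambda=v_p$. At that moment two roots reach $t_p$, from opposite sides of $\sigma$.

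*Step 2: components of arcs off the slit.* Let $\Omega=\{0<|t|\le3\}\setminus\sigma$, with $\arg t$ running from about $\phi-2\pi$ to about $\phi$. The complement of the graphs of the branches in $\Omega\times\mathbb C$ is a trivial fibration over $\Omega$. An arc $a\subset\Omega$ from a root of $Q$ to $|t|=3$ defines a path $(t,t+\lambda)$ in this complement. Hence it defines a homotopy class $[a]$ of paths in a fibre, from a marked point of $Y$ to infinity, together with an end-phase.

By Step 1, we can transport $a$ within $\Omega$ as $\lambda$ moves along $\gamma_p$, and $[a]$ does not change. At $|\lambda|=1$, it is the class of the arc used to define the marking. Homotopic arcs are isotopic. So $\mathcal N_a$ is always $\pi^*$ of the component of $[a]$.

*Step 3: the colliding pair.* For $\lambda$ near $v_p$, let $a_+$ and $a_-$ run from the two colliding roots along the upper and lower sides of the part $|T|\ge1$ of $\sigma$, with end-phases near $\phi$. They are consecutive in some system, and $h_{\gamma_p}$ is their half twist.

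To compute $[a_-]$, use the fibre coordinate $w/u(t)$. At $\lambda=v_p$, the path is $(t+v_p)/u(t)$, which is asymptotic to $(sT+1-s)/T^s$. It leaves $1$ in the positive direction and follows the real axis, passing above each $\alpha>1$. By (G), no other branch enters a thin sector around this path. So $[a_-]$ is the class of the ray defining $\mathcal B_p$, and $\mathcal N_{a_-}=\pi^*\mathcal B_p$.

If we lower the end-phase of $a_+$ by $2\pi$, the same computation applies with $\arg t$ also lowered by $2\pi$. It gives $\pi^*(\mathcal B_p\otimes L^{-1}\otimes\omega_Y^{-1})$. Applying the Serre functor and (5.2) yields $\mathcal N_{a_+}=\pi^*\mathcal B_p(-X_0)$. ∎

**Lemma 5.4.** *For every arc $\gamma$ as above, $\mathcal D_\gamma$ realizes $h_\gamma$.*

*Proof.* For the $\gamma_p$ this follows from Lemmas 5.3 and 5.1(3).

The loops around the $\gamma_p$ and the loops in $|\lambda|\ge1$ generate the fundamental group of the nonsingular set. The former act on the marking by autoequivalences, and the latter act trivially. Since autoequivalences commute with transport, all conjugates of the latter act trivially too. So the claim is unaffected by moving $\gamma$ across a singular value with $|\lambda|\ge1$.

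Suppose that it holds for consecutive arcs $\gamma_1,\gamma_2$, and let $\gamma_2'$ be $\gamma_2$ rerouted to precede $\gamma_1$. Coming in along $\gamma_2'$ amounts to traversing the loop around $\gamma_1$ and then coming in along $\gamma_2$. Hence $h_{\gamma_2'}=h_{\gamma_1}^{-1}h_{\gamma_2}h_{\gamma_1}$. By Lemma 5.1(1), $h_{\gamma_1}$ acts on the marking as $T_1=T_{\mathcal D_{\gamma_1}}$. By Lemma 5.1(2),
$$j_*\mathcal D_{\gamma_2'}=T_1j_*\mathcal D_{\gamma_2},\qquad T_{\mathcal D_{\gamma_2'}}\cong T_1T_{\mathcal D_{\gamma_2}}T_1^{-1}.$$
So the claim holds for $\gamma_2'$. The inverse move is handled by $T_1^{-1}$.

The braid group of $\mathbb C^\times$ is generated by the half twists of cyclically consecutive points and the cyclic shift, and the shift only relabels the $\gamma_p$. So these moves produce every arc from a nonzero eigenvalue. ∎

### 5.3. Proof of Theorem 1.2(2)

Choose a nonempty subset $U\subset U_X$, Zariski open in $q$, over which two things hold:

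- the discriminant of $tQ_{\tau,\lambda}(t)$, as a polynomial in $\lambda$, has constant degree and a constant number of distinct roots;
- (∗) holds for large $|\lambda|$, locally uniformly in $\tau$.

We may assume $\tau_0\in U$. By Proposition 4.4, the eigenvalues of $X$ are singular values for a Zariski dense set of parameters, and hence throughout $U$.

Let $g$ be a path in $U_X$ from $\tau_0$ to $\tau_0+2\pi\mathbf iM$. We may deform it into $U$. Take the arc $\gamma_p$ at the end of $g$, and transport it back, avoiding singular values, to an arc $\gamma$ at $\tau_0$.

Braid monodromy is homotopy invariant, so transport along $g$ at large $|\lambda|$ takes $h_\gamma$ to $h_{\gamma_p}$. By §5.2, it takes the marking of $\mathcal N$ to its twist by $\pi^*M$. By Lemma 5.4, $\mathcal D_\gamma\otimes M^{-1}$ therefore realizes $h_{\gamma_p}$. Lemma 5.3 and the uniqueness in Lemma 5.1(3) give
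$$\mathcal D_\gamma=\mathcal D_{\gamma_p}\otimes M.$$

The component at $0$ is determined by the others. Thus transport along $g$ takes $\mathcal D$ to $\mathcal D\otimes M$. For trivial $M$, this shows that $\mathcal D$ extends to a locally constant family over $U_X$. For general $M$, it is the required equivariance. By Lemma 2.1(2), the family induces the Stokes markings. ∎

## 6. Complete intersections in products of projective spaces

**Lemma 6.1.** *The product $\mathbb P=\mathbb P^{n_1}\times\dots\times\mathbb P^{n_r}$ has property (M), and the component at each eigenvalue is generated by an exceptional object.*

*Proof.* For $\mathbb P^n$ at $\tau=0$, the radial ray of phase $2\pi k/(n+1)$ carries $[\mathcal O(-k)]$ [GGI16, §5]. Beilinson's collection lifts this to a marking. Adding $2\pi\mathbf i$ times the hyperplane class rotates the rays by $2\pi/(n+1)$, and so tensors the marking with $\mathcal O(1)$.

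For a product, the eigenvalues are the sums of those of the factors, and are distinct for general $\tau$. To parallel rays we attach the exterior products of the components for parallel rays. Flat sections are tensor products, so these induce the Stokes decompositions.

Each set $R_u$ in the proof of Lemma 2.1(2) is a union of products of such sets for the factors. The subcategory it generates is therefore locally constant. That proof now shows that our decompositions form a locally constant family of markings. Equivariance is inherited from the factors. We give the point $0$ the zero category. ∎

*Proof of Theorem 1.1.* Let $X_j\subset\mathbb P$ be cut out by the first $j$ equations. If all $X_j$ are smooth, Lemma 6.1 and Theorem 1.2(2) show inductively that they have property (M). By (5.1), the components at nonzero points are generated by exceptional objects. The theorem then follows from §2.3.

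In general, the $X_j$ are Gorenstein complete intersections. Run the same induction with $\mathrm{Perf}(X_j)$, using the marked points of a smooth chain of the same multidegrees. The categorical arguments of Lemma 4.3 and Section 5 need only that the schemes are projective and Gorenstein, that the divisors are Cartier, and that the $\iota^*\mathcal B_p$ are admissible. The last condition holds because these categories are generated by exceptional objects.

These objects arise from line bundles by restriction and by mutation through one another. So their classes are the same integral combinations of line bundles as for the smooth chain. The Stokes decomposition of $X$ is deformation invariant, so the resulting marking induces it. ∎

**Remark 6.2.** Sanda and Shamoto also include odd cohomology. For these $X$, it lies in the middle degree and belongs to $\mathcal R$. The proof in Appendix A shows that its eigenvalue is the marked point of $\mathcal R$. So Theorem 1.1 holds for the full cohomology.

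**Corollary 6.3.** *Let $X$ be a hypersurface as in Theorem 1.1, of multidegree $(a_1,\dots,a_r)$, with $a_1/(n_1+1)$ minimal among the $a_k/(n_k+1)$. Put $\mathbb P'=\prod_{k>1}\mathbb P^{n_k}$. For a suitable parameter and system, the exceptional components in (5.1) generate*
$$\big\langle\,\iota^*\big(\mathcal O(-k)\boxtimes D^b(\mathbb P')\big)\,\big\rangle_k,$$
*where $k$ runs over $n_1+1-a_1$ consecutive integers. In particular, Gamma conjecture II holds for $H_{n,m}$ with $n\ge m\ge2$.*

*Proof.* The nonzero branches are $\sum_k(n_k+1)\xi_k$, where $\xi_k^{n_k+1}=q_kx^{a_k}$. Take $\tau$ general, and then make $|q_1|$ large. All these branches have exponent $a_1/(n_1+1)$. The phases of saddles cluster around the numbers
$$\phi_k=\frac{\arg q_1+2\pi k}{n_1+1-a_1}.$$
The cluster at $\phi_k$ contains one saddle for each eigenvalue of $\mathbb P'$. By genericity, $\phi_k$ is parallel to no direction at $\phi_k$ of a difference of eigenvalues of $\mathbb P'$. The corresponding $\mathcal B_p$ are therefore the exterior products of $\mathcal O(-k)$ with the members of one full exceptional collection on $\mathbb P'$. This proves the first claim.

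The hypersurface $H_{n,m}$ is a $\mathbb P^{n-1}$-bundle over $\mathbb P^m$. By [Orl92], $n$ consecutive twists of $D^b(\mathbb P^m)$ generate its derived category, so $\mathcal R=0$. At a general parameter, the $K_u$ are then spanned by the members $E_u$ of a full exceptional collection. Both $\mathcal Z(E_u)$ and the normalized asymptotic solution have self-pairing $1$, so they agree after a shift of $E_u$. ∎

## Appendix A. Proof of Proposition 3.2

The operator preserves $\ker\iota_*$, which lies in a single degree. So only classes with $c_1(X)\cdot d=1$ contribute. Since $-K_Y-L$ is ample, an unpointed genus-zero stable map to $Y$ in such a class has domain $\mathbb P^1$. The universal curve $p:\mathcal U\to\overline{\mathcal M}_{0,0}(Y,d)$ is thus a $\mathbb P^1$-bundle, and its fibre square $\mathcal U^2$ is $\overline{\mathcal M}_{0,2}(Y,d)$. Let $\Delta\subset\mathcal U^2$ be the diagonal.

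By [KKP03], the virtual class for $X$ is the refined Euler class of the section of $p_*\mathrm{ev}^*L$ given by the equation of $X$. On $\mathcal U^2$, this bundle has a filtration with quotients $\mathrm{ev}_1^*L$, $\mathrm{ev}_2^*L(-\Delta)$, and the bundle $W$ of sections vanishing on the sum of the two marked points.

Let $f_i$ be the equation of $X$ at the $i$-th point. On $\{f_1=0\}$, the section $f_2$ is the product of the equation of $\Delta$ and the induced section of $\mathrm{ev}_2^*L(-\Delta)$. By additivity of refined first Chern classes, the virtual class pushes forward to $X\times X$ as
$$(\iota\times\iota)^!\,\mathrm{ev}_*\big(e(W)\cap[\mathcal U^2]^{\rm vir}\big)-(\mathrm{diag})_*\,\iota^!\,\mathrm{ev}_*\big(e(W|_\Delta)\cap[\mathcal U]^{\rm vir}\big).$$
The first term is restricted from $Y\times Y$, so it annihilates $\ker\iota_*$. The filtration by order of vanishing gives $e(W|_\Delta)=\prod_{k=2}^\ell(\mathrm{ev}^*L+k\psi)$. Its push-forward to $Y$ has top dimension, and pairing with a point shows that it equals $N_d[Y]$. So the class $d$ contributes $-N_dq^d$. ∎

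## Appendix B. Proof of Lemma 4.2

For small $y$, the branches of exponent less than $s$ lie outside $|w|\le3R|u(t)|$. A partition of unity therefore gives a smooth function $g(t,w)$ along the path such that:

- $g=t\tilde u'/\tilde u$ at $w=\tilde u(t)$, for every nonzero branch $\tilde u$ of exponent at most $s$;
- $g=s+O(|yt|^\eta)$ for $|w|\le2R|u(t)|$, and $g=s_0$ for large $|w|$;
- $g$ is everywhere within $O(|yt|^\eta)$ of $[s_0,s]$.

Transport the ray by the flow $d\log w=g\,d\log t$. This flow follows the branches just listed and keeps the tail straight. Since $\arg t$ is monotone and the errors integrate to $o(1)$, the bound on $\arg w$ follows.

Over all the times when $|w/u|\le2R$, the total variation of $\log(w/u)$ is $o(1)$. A point that ever has $|w/u|\ge2R$ therefore has $|w/u|\ge R$ afterwards. Any other point keeps its initial value of $w/u$ up to a factor $1+o(1)$. These are the two alternatives. In both, $|w|\ge|u|/2$, so the arc also avoids $0$ and the branches of larger exponent. ∎

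## References

[Add16] N. Addington, *New derived symmetries of some hyperkähler varieties*, Algebr. Geom. 3 (2016).

[Bal00] W. Balser, *Formal power series and linear systems of meromorphic ordinary differential equations*, Springer, 2000.

[BK89] A. Bondal and M. Kapranov, *Representable functors, Serre functors, and mutations*, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).

[CG07] T. Coates and A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[Cot22] G. Cotti, *Cyclic stratum of Frobenius manifolds, Borel–Laplace $(\alpha,\beta)$-multitransforms, and integral representations of solutions of quantum differential equations*, Mem. Eur. Math. Soc. 2 (2022).

[Dub98] B. Dubrovin, *Geometry and analytic theory of Frobenius manifolds*, Proc. ICM 1998, Vol. II.

[FZ19] B. Fang and P. Zhou, *Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry*, arXiv:1903.05300.

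[GGI16] S. Galkin, V. Golyshev and H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).

[GI19] S. Galkin and H. Iritani, *Gamma conjecture via mirror symmetry*, Adv. Stud. Pure Math. 83 (2019).

[HK23] X. Hu and H.-Z. Ke, *Gamma conjecture II for quadrics*, Math. Ann. 387 (2023).

[HKLS26] J. Hu, H.-Z. Ke, C. Li and J. Song, *Gamma conjectures for Milnor hypersurfaces*, arXiv:2610.31150.

[HKLSu26] J. Hu, H.-Z. Ke, C. Li and Z. Su, *Gamma conjecture II via global Gamma-I*, arXiv:2606.07418.

[Iri09] H. Iritani, *An integral structure in quantum cohomology and mirror symmetry for toric orbifolds*, Adv. Math. 222 (2009).

[Iri11] H. Iritani, *Quantum cohomology and periods*, Ann. Inst. Fourier 61 (2011).

[Iri23] H. Iritani, *Gamma classes and quantum cohomology*, Proc. ICM 2022, Vol. IV; arXiv:2307.15938.

[Ke24] H.-Z. Ke, *Conjecture $\mathcal O$ for projective complete intersections*, Int. Math. Res. Not. (2024).

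[KKP03] B. Kim, A. Kresch and T. Pantev, *Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee*, J. Pure Appl. Algebra 179 (2003).

[KS20] A. Kuznetsov and M. Smirnov, *Residual categories for (co)adjoint Grassmannians in classical types*, arXiv:2001.04148.

[Kuz06] A. Kuznetsov, *Hyperplane sections and derived categories*, Izv. Math. 70 (2006).

[Li26] X. Li, *Gamma conjecture II and explicit Stokes data for a quadric projective bundle*, arXiv:2610.13331.

[Orl92] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

[Sei08] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, European Mathematical Society, 2008.

[SS20] F. Sanda and Y. Shamoto, *An analogue of Dubrovin's conjecture*, Ann. Inst. Fourier 70 (2020).
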